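\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathsf{T}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\begin{center}
\textbf{\Large Spin-1/2 $XXZ$ chains with $\Delta\geq1$ by separation of variables:}\vspace{2pt}

\textbf{\Large Spectrum in polynomial time and exponential fast-forwarding}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{small}
\begin{itemize}
\item[] \textbf{Abstract}\,\,\,We study the computational cost of the exact solution of the periodic $XXZ$ chain with $N$ sites and anisotropy $\Delta\geq1$. We turn an orthogonality argument from the separation of variables (SOV) into a quantitative estimate and obtain: \textsf{I)} An orthogonality relation for the eigenvalues of the fused transfer matrices. \textsf{II)} An inverse polynomial lower bound on the distance between any two points of their joint spectrum. \textsf{III)} A labelling of all eigenstates by strings of $N$ signs, and a deterministic classical algorithm which computes the energy of any given label to $p$ bits in time polynomial in $N$ and $p$. \textsf{IV)} A quantum circuit which implements $e^{-i\tau H}$ to accuracy $\ep$ with a number of gates polynomial in $N$, $1/\ep$ and $\log(2+|\tau|)$. No string hypothesis is used. The regime $|\Delta|<1$ is not covered.
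\end{itemize}
\end{small}

\tableofcontents

\section{Introduction}

An integrable chain is called exactly solved once its spectrum has been expressed through the Bethe equations. This does not say what it costs to use the solution, and two basic questions about that cost have remained open for interacting chains.

The first is whether every solution of the Bethe equations can be computed in polynomial time. Numerical methods exist\footnote{See \cite{HNS,MV} for the Heisenberg chain and \cite{FESG} for Gaudin models.}, but they come with no such guarantee. The problem is raised in \cite{VD2} and in \cite{LPSC}.

The second is whether integrability allows a quantum computer to \emph{fast-forward} the dynamics, that is, to reach exponentially long times with polynomially many gates. Verstraete, Cirac and Latorre \cite{VCL} obtained circuits of time-independent size for free fermions, and named the Bethe ansatz models as the next challenge. The Hamiltonians known to admit exponential fast-forwarding are commuting, quadratic or efficiently block-diagonalizable \cite{AA,GSS}, while generic local Hamiltonians do not admit it \cite{LPC}. For the $XXZ$ chain, even the published circuits for a single general eigenstate have exponential cost\footnote{See \cite{VD1,VD2,LON,So,RN}. The folded $XXZ$ chain, a limit of infinite anisotropy, is an exception \cite{Ru}.}.

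Here we answer both questions affirmatively for the periodic $XXZ$ chain with $\Delta\geq1$. The answers are Theorems \ref{Th-classical} and \ref{Th-ff}.

\subsection{The role of the SOV method}

Both algorithms follow an eigenstate along a path of integrable models, starting from a point where it is almost a product state. The energy levels are exponentially dense, so the Hamiltonian alone cannot keep the states apart. As proposed in \cite{LPSC}, one should use the conserved charges. What is needed is therefore a quantitative form of the simplicity of the transfer matrix spectrum.

In Sklyanin's SOV \cite{Sk}, as developed by Niccoli for the antiperiodic $XXZ$ chain \cite{N}, the spectrum is described by $N$ quadratic equations, and scalar products are determinants of $N\times N$ matrices. Corollary 4.1 of \cite{N} shows that eigenstates with distinct eigenvalues $t,\tilde t$ are orthogonal. Its proof subtracts the two Baxter equations and finds that $t-\tilde t$ is a null vector of the scalar product matrix.

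We use this idea in the opposite direction. The same subtraction, applied to the fusion relations, makes $t-\tilde t$ a null vector of a Hermitian form. We show that this form would be positive on $t-\tilde t$ if the two eigenvalues were close. Hence they are not close. The quadratic equations enter a second time, as the starting point of the classical algorithm.

\section{The twisted 6-vertex chain}

\subsection{Transfer matrices and fusion relations}

Let $N\geq3$. The parameters are $\eta\geq0$, a twist $\theta\in[0,\pi/2]$ and real inhomogeneities $\xi_1,\dots,\xi_N$. We set
\[
s(y)=\frac{\sin\eta y}{\eta},\qquad \vp(y)=\prod_{a=1}^N s(y-\xi_a),\qquad f^{[k]}(y)=f(y+ik/2),\qquad f^*(y)=\overline{f(\bar y)},
\]
with $s(y)=y$ for $\eta=0$. The letter $x$ denotes a real variable.

Let $V_n=\mathbb C^n$ have the orthonormal basis $|k\rangle$, $k=-\frac{n-1}2,\dots,\frac{n-1}2$. With $[k]=\sinh\eta k/\sinh\eta$, put
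\[
S^z|k\rangle=k|k\rangle,\qquad S^+|k\rangle=\sqrt{[n/2]^2-[k+1/2]^2}\,|k+1\rangle,\qquad S^-=(S^+)^\dagger .
\]
The Lax operator, written as a matrix in the space of one site, and the transfer matrices are
\begin{gather}
L_n(y)=\begin{pmatrix}s(y+iS^z)&s(i)S^-\\ s(i)S^+&s(y-iS^z)\end{pmatrix},\\
\T_n(y)=\tr_{V_n}e^{2i\theta S^z}L_{n,N}(y-\xi_N)\cdots L_{n,1}(y-\xi_1).
\end{gather}
Thus $\T_0=0$, $\T_1=\vp$, and $\T\equiv\T_2$ is the 6-vertex transfer matrix. The following facts are standard \cite{KR,KNS}. All the $\T_n(y)$ commute with each other and with the magnetization $\mathsf S^z=\frac12\sum_a\sigma^z_a$. They satisfy $\T_n(y)^\dagger=\T_n(\bar y)$ and, for $n\geq1$,
\begin{align}
\T^{[n]}\,\T_n&=\vp^{[n-1]}\T_{n+1}^{[1]}+\vp^{[n+1]}\T_{n-1}^{[-1]},\label{fusion}\\
\T_n^{[1]}\T_n^{[-1]}&=\vp^{[n]}\vp^{[-n]}+\T_{n+1}\T_{n-1}.\label{Tsystem}
\end{align}
On a joint eigenvector we denote the eigenvalues of $\T$, $\T_n$, $\mathsf S^z$ by $t$, $t_n$, $S$. The $t_n$ are real on the real axis and are determined by $t$. We call the spectrum \emph{simple} if $(t,S)$ determines the eigenvector up to a factor.

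Equation \eqref{Tsystem} for $n=2$ contains the quadratic equations of the SOV method\footnote{See \cite{N} for the antiperiodic twist and \cite{MN} for diagonal twists.}:
\begin{equation}\label{sov}
t(\xi_a+i/2)\,t(\xi_a-i/2)=\vp(\xi_a+i)\,\vp(\xi_a-i),\qquad a=1,\dots,N.
\end{equation}
For $\eta>0$ the function $t/\vp$ has period $\pi/\eta$, and
\begin{equation}\label{limits}
t(y)/\vp(y)\to2\cos(\theta\mp i\eta S)\qquad\text{as }\im y\to\pm\infty .
\end{equation}

\subsection{The periodic $XXZ$ Hamiltonian}

For $\theta=0$, $\xi=0$ and $\Delta=\cosh\eta$, the operator $\T(i/2)/s(i)^N$ is the lattice translation, and
\begin{equation}\label{H}
H=\sum_{a=1}^N\big(\sigma_a^x\sigma_{a+1}^x+\sigma_a^y\sigma_{a+1}^y+\Delta\,\sigma_a^z\sigma_{a+1}^z\big)=2s(i)\,\T'(i/2)\,\T(i/2)^{-1}-N\Delta,
\end{equation}
where $\sigma_{N+1}=\sigma_1$. For even $N$, rotating every second spin maps $H$ at $\Delta$ to $-H$ at $-\Delta$. So for even $N$ our results also hold for $\Delta\leq-1$.

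\subsection{Normalized transfer matrices}

Define
\begin{equation}
\U_n(y)=\frac{\T_n(y+i/2)}{\vp(y+in/2)},\qquad \C_n(y)=\U_n(y)\,\U_n(\bar y),
\end{equation}
with eigenvalues $u_n$ and $c_n$.

\begin{proposition}\label{P-unitary}
For real $x$ and for $|\im y|<1/2$, the operators $\U_n(x)/n$ and $\C_n(y)/n^2$ are normalized partial traces, over $V_n$ and $V_n\otimes V_n$ respectively, of products of $N+1$ unitary matrices. Each matrix acts on the auxiliary space and on at most one site. In particular
\begin{equation}\label{apriori}
|u_n(x)|\leq n,\qquad |c_n(y)|\leq n^2\quad\text{for }|\im y|\leq1/2 .
\end{equation}
\end{proposition}

\begin{proof}
The matrix $L_n(y+i/2)$ is a direct sum of two scalars $s(y+in/2)$ and of blocks
\[
\begin{pmatrix}s(y+i\mu)&i\beta\\ i\beta&s(y-i\mu)\end{pmatrix},\qquad \beta\in\mathbb R,\quad \beta^2=s(i\mu)^2-s(in/2)^2 .
\]
Multiplying the blocks gives
\begin{equation}\label{inverse}
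L_n(\bar y+i/2)^\dagger L_n(y+i/2)=s(y+in/2)\,s(y-in/2)\equiv w(y).
\end{equation}
For real $y$ this proves the statement on $\U_n$.

Now let $y=x+iv$ with $|v|<1/2$. On $V_n\otimes V_n\otimes\mathbb C^2$ consider
\[
\mathbb L=L_n^{(1)}(y+i/2)L_n^{(2)}(\bar y+i/2),\qquad \tilde{\mathbb L}=L_n^{(1)}(\bar y+i/2)L_n^{(2)}(y+i/2).
\]
By \eqref{inverse}, $\mathbb L^\dagger\tilde{\mathbb L}=|w(y)|^2$.

We use the $R$-matrix of $V_n\otimes V_n$ \cite{Ji,CP}. For $|v|<1/2$ there is a unique matrix $\check R(v)$ which fixes the product of the highest vectors and satisfies $\check R\,\mathbb L=\tilde{\mathbb L}\check R$ for all $x$. It is invertible, continuous in $v$ and equal to $1$ at $v=0$, and it commutes with $S^z\otimes1+1\otimes S^z$.

It follows that $\mathbb L^\dagger\check R\,\mathbb L=|w|^2\check R$. The adjoint of this identity shows that $\check R^\dagger$ is also an intertwiner, so $\check R^\dagger=\check R$ by uniqueness. By continuity and invertibility, $\check R(v)$ is positive definite\footnote{Positivity of this kind, for complex conjugate spectral parameters, is used in \cite{MTV2}.}. Hence $\check R^{1/2}\mathbb L\check R^{-1/2}/|w|$ is unitary.

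The conjugation is the same at all sites and commutes with the twist, so it does not change the trace. Finally, $|s(y+in/2)s(\bar y+in/2)|=|w(y)|$. The bound for $|\im y|=1/2$ follows by continuity.
\end{proof}

We also need the meromorphic functions
\begin{equation}
e_n=u_nu_n^*=1+Y_n,\qquad Y_n=\frac{t_{n+1}t_{n-1}}{\vp^{[n]}\vp^{[-n]}},
\end{equation}
where the second expression for $e_n$ is \eqref{Tsystem}. We have $e_1=1$. For $n\geq2$ the poles of $e_n$ lie on $|\im y|=n/2$, and $|e_n|=|c_n|$. Moreover,
\begin{gather}
Y_n(y)\,Y_n(y+i)=e_{n+1}(y+i/2)\,e_{n-1}(y+i/2),\label{Ysystem}\\
Y_n(x+i/2)=u_{n+1}(x)\,u_{n-1}(x)\,\vp^{[n-1]}(x)/\vp^{[1-n]}(x).\label{Yboundary}
\end{gather}

\begin{lemma}\label{L-regular}
Let $X\geq N$ and $2\leq n\leq X$. Consider the box $|x|\leq X$, $|v|\leq1/2$, $0\leq\eta\leq X$, $0\leq\theta\leq\pi/2$, $|\xi_a|\leq X$, and put $y=x+iv$. The operators $\U_n(x)$, $\C_n(y)$, $\U_n(y)\U_n(\bar y)^\dagger$ and their adjoints continue holomorphically in $(x,v,\eta,\theta,\xi)$ to the $X^{-C}$-neighbourhood of the box, with norm at most $3n^2$. Here $C$ is an absolute constant. In particular they are Lipschitz on the box, with a constant polynomial in $X$.
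\end{lemma}

\begin{proof}
On the box these operators are normal, so their norms are at most $n^2$ by \eqref{apriori}.

The square roots in $S^\pm$ occur in pairs in the trace. So the numerators are entire, and they are bounded by $\exp X^{O(1)}$ near the box. Each factor of a denominator has the form $s(z)$ with $|\im z|\geq1/2$. On the box, $|s(z)|\geq\sinh(\eta|\im z|)/\eta\geq1/2$. Within distance $X^{-2}$, its derivatives in $z$ and $\eta$ are at most $X^{O(1)}$ times this value. Hence $|s(z)|\geq1/4$ in an $X^{-O(1)}$-neighbourhood of the box.

The operators are therefore holomorphic there and bounded by $\exp X^{O(1)}$. Lemma \ref{L-two} of the appendix concludes the proof.
\end{proof}

\section{Orthogonality of the eigenvalues}\label{S-orth}

In this section and the next we treat two kinds of parameter points:
\begin{itemize}
\item[(a)] $\eta>0$, with $\theta$ and $\xi$ arbitrary;
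\item[(b)] the isotropic point $\eta=0$, $\theta=0$, $\xi=0$.
\end{itemize}
A point has \emph{size} $\Lambda$ if $N,\eta,|\xi_a|\leq\Lambda$ and, in case (a), $1/\eta\leq\Lambda$. We write $A\lesssim B$ if $A\leq C\Lambda^CB$ for an absolute constant $C$. Integrals and the norm $\|\cdot\|$ of $L^2$ are taken over one period $\pi/\eta$ in case (a), and over $\mathbb R$ in case (b).

In case (b) the transfer matrices commute with $SU(2)$. Expanding the trace on a state of total spin $j$ gives
\begin{equation}\label{casimir}
t(y)=2y^N+\big(\tfrac{3N}4-j(j+1)\big)y^{N-2}+\dots
\end{equation}
Also $L_n(y+i/2)/(y+in/2)=1+O(n/|y|)$, so that
\begin{equation}\label{far}
|u_n(y)-n|\leq CNn^2/|y|\qquad\text{for }|y|\geq CNn .
\end{equation}

Let $t\neq\tilde t$ be two eigenvalues with the same $S$ and, in case (b), the same $j$. A tilde marks the quantities attached to $\tilde t$. Define
\begin{equation}
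f=\frac{t-\tilde t}{\vp^{[1]}\vp^{[-1]}},\qquad g_n=f^{[n]}t_n,\qquad \tilde g_n=f^{[n]}\tilde t_n,\qquad h_n=g_n-\tilde g_n .
\end{equation}
Then $g_1=\tilde g_1=u_2-\tilde u_2\neq0$ and $h_1=0$. Also
\begin{equation}\label{gn}
g_n=g_1^{[n-1]}\,t_n/\vp^{[n-1]}.
\end{equation}

\begin{lemma}\label{L-tail}
The series $\sum_n(\|g_n\|^2+\|\tilde g_n\|^2)$ converges. There is $n_0\lesssim1$, depending only on $\Lambda$, such that $\sum_{n>n_0}\|h_n\|^2\leq\frac12\|g_1\|^2$.
\end{lemma}

\begin{proof}
(a) The function $g_1$ is periodic and holomorphic for $\im y>-1$. By \eqref{limits} it vanishes at $+i\infty$. So it is a series in $e^{2ik\eta y}$ with $k\geq1$, and $\|g_1^{[n-1]}\|\leq e^{-\eta(n-1)}\|g_1\|$.

By \eqref{apriori} and the maximum principle on $|\im y|\leq1/2$, we have $|t_n(x)|\leq n(\cosh(\eta n/2)/\eta)^N$. Also $|\vp^{[n-1]}(x)|\geq(\sinh(\eta(n-1)/2)/\eta)^N$. Hence, for $n\geq2$,
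\begin{equation}\label{tail-a}
\|g_n\|\leq n\,\big(e^{\eta/2}\coth(\eta/2)\big)^Ne^{-\eta(n-1)}\|g_1\| .
\end{equation}

(b) The function $g_1$ is a polynomial of degree at most $N$ in $\zeta=(y-i)/(y+i)$. By \eqref{casimir} it has a triple zero at $\zeta=1$. Bernstein's inequality for its third derivative gives
\[
|g_1(y)|\leq2N^3\|g_1\|_\infty|y+i|^{-3}\qquad(\im y\geq0),
\]
where $\|\cdot\|_\infty$ is the supremum on $\mathbb R$. Parseval's identity on $|\zeta|=1$ gives $\|g_1\|_\infty^2\leq(N+1)\|g_1\|^2$.

The norm of $L_n(x)$ is $|x+i(n+1)/2|$, so $|t_n(x)|\leq n|\vp^{[n+1]}(x)|$. For $n>2N$ we have $|\vp^{[n+1]}/\vp^{[n-1]}|\leq e$ on $\mathbb R$, and therefore
\begin{equation}\label{tail-b}
|g_n(x)|\leq CN^4\,n\,|x+in/2|^{-3}\|g_1\|,\qquad \|g_n\|^2\leq CN^8n^{-3}\|g_1\|^2 .
\end{equation}

In both cases the same bounds hold for $\tilde g_n$, and the lemma follows.
\end{proof}

\begin{proposition}\label{P-orth}
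The following orthogonality relation holds:
\begin{equation}\label{orth}
\sum_{n\geq1}\int g_n\overline{\tilde g_n}\,dx=\sum_{n\geq1}\int|f(x+in/2)|^2\,t_n(x)\,\tilde t_n(x)\,dx=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let
\[
W_n=\frac{t_{n+1}^{[1]}\tilde t_n-\tilde t_{n+1}^{[1]}t_n}{\vp^{[n+1]}},\qquad F_n=W_nf^{[-n]},\qquad W_0=F_0=0 .
\]
Multiply \eqref{fusion} for $t$ by $\tilde t_n$, multiply \eqref{fusion} for $\tilde t$ by $t_n$, and subtract. This gives $f^{[n]}t_n\tilde t_n=W_n-W_{n-1}^{[-1]}$. Multiplying by $f^{[-n]}$, we find on the real axis
\[
g_n\overline{\tilde g_n}=F_n-F_{n-1}^{[-1]} .
\]

For $n\geq2$ the poles of $F_n$ lie on the lines $\im y=\pm(n+1)/2$ and $\im y=(n-1)/2$. The poles of $F_1=g_1g_1^*$ lie on $\im y=\pm1$. So every $F_n$ is holomorphic on $-1/2\leq\im y\leq0$. It is periodic in case (a) and is $O(|y|^{-3})$ in case (b). Thus $\int F_n^{[-1]}=\int F_n$, and the sum of the first $n$ terms of \eqref{orth} equals $\int F_n$. On the real axis,
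\[
F_n=(u_{n+1}-\tilde u_{n+1})\,\overline{\tilde g_n}-\tilde u_{n+1}\overline{h_n}.
\]

In case (a), $\int F_n\to0$ by \eqref{apriori} and \eqref{tail-a}.

In case (b), keep $N$ fixed and let $n\to\infty$. The normalized trace of a monomial in the components of $2\vec S/n$ tends to the average of that monomial over the unit sphere. So for $y=x$ and for $y=x+i/2$, uniformly in $x$,
\[
\frac{\T_n(y)}n=\int_{S^2}\prod_{a=1}^N\Big(x+\frac{in}2\,\vec\omega\cdot\vec\sigma_a\Big)d\omega+o(|x+in/2|^N).
\]
The integral commutes with $SU(2)$ and with all permutations of the sites. By Schur--Weyl duality it is a scalar on the states of total spin $j$. Hence $u_{n+1}-\tilde u_{n+1}=o(n)$ and $t_n-\tilde t_n=o(n)|\vp^{[n+1]}|$, uniformly on $\mathbb R$.

By \eqref{tail-b}, $\int|\tilde g_n|=O(1/n)$. The same estimate with $t_n-\tilde t_n$ in place of $t_n$ gives $\int|h_n|=o(1/n)$. So $\int F_n\to0$ here too.
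\end{proof}

\textbf{Remark 1.} The integration over the lines $\im y=n/2$ is that of the SOV measure of the $SL(2,\mathbb C)$ magnet \cite{DKM}. The positivity which we exploit next is a discrete analogue of the one behind Faltings' transversality theorem for real projective structures \cite{Fa}.

\section{Separation of the spectrum}

With $n_0$ as in Lemma \ref{L-tail}, define the distance of two eigenvalues by
\begin{equation}
d=\max_{2\leq n\leq n_0+1}\ \max\Big\{\sup_{x\in\mathbb R}|u_n-\tilde u_n|,\ \sup_{|\im y|\leq1/2}|c_n-\tilde c_n|\Big\}.
\end{equation}
The functions $t_n(x)$ can be exponentially smaller than their natural normalization. So a small $d$ does not obviously control the ratio $\tilde t_n/t_n$. The next lemma controls it where this is needed.

\begin{lemma}\label{L-ratio}
There is $d_0\gtrsim1$ with the following property. If $d\leq d_0$, $2\leq n\leq n_0$ and $|e_n(x-i/2)|\geq1/2$, then $|\tilde t_n(x)/t_n(x)-1|\lesssim d$.
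\end{lemma}

\begin{proof}
Put $y_0=x-i/2$ and $\nu=1/(10n^4)$. We first join $y_0$ to the real axis by a connected set $\Gamma$, contained in $-1/2\leq\im y\leq0$, on which $|e_n|\geq\nu$.

The function $\Pi(y)=e_n(y)e_n(y+i)$ is holomorphic for $-1<\im y<0$. Its modulus is invariant under reflection in the line $\im y=-1/2$, and $\Pi(y_0)=|e_n(y_0)|^2\geq1/4$. Suppose that $|e_n(y)|\leq\nu$ at a point of this strip. Then $|Y_n(y)|\geq1/2$, and \eqref{Ysystem} and \eqref{apriori} give $|e_n(y+i)|\leq2n^4$. Thus
\[
|\Pi(y)|>1/5\quad\Longrightarrow\quad|e_n(y)|>\nu .
\]

In case (a) we work modulo the period. By the maximum principle, the component of $\{|\Pi|>1/5\}$ containing $y_0$ is not relatively compact in the strip. Reflect its lower part upwards and take the closure. This is $\Gamma$.

In case (b), by \eqref{far} there is $X_1\lesssim1$ such that $|u_n-n|\leq1/2$ for $|\re y|\geq X_1-1$, $|\im y|\leq1$. There $|e_n|\geq2$. If $|x|\geq X_1$, let $\Gamma$ be a vertical segment. Otherwise apply the previous argument inside $|\re y|<X_1$, and add a vertical segment if the component reaches a lateral side.

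Next consider $r=\tilde u_n/u_n=\tilde t_n^{[1]}/t_n^{[1]}$. It is meromorphic, and real on $\im y=-1/2$. By \eqref{Yboundary}, its complex conjugate and the maximum principle, $|e_n-\tilde e_n|\lesssim d$ on $|\im y|\leq1/2$. On this strip $e_n$ has Lipschitz constant $\lesssim1$, by Lemma \ref{L-regular} and \eqref{far}.

Choose $\rho\gtrsim1$ and $d_0\gtrsim1$ small enough, and let $D$ be a disc of radius $4\rho$ centred on $\Gamma$. On the part of $D$ with $\im y\geq-1/2$, both $|e_n|$ and $|\tilde e_n|$ are at least $\nu/4$. There $r$ has no zero or pole. Since $u_n/\overline{u_n}=c_n/\overline{e_n}$, we also have
\[
|r/\bar r-1|\lesssim d .
\]
By reflection in $\im y=-1/2$, both facts hold on all of $D$. So $\im\log r$ stays within $\lesssim d$ of one multiple of $\pi$ on $D$. By the Borel--Carath\'eodory inequality, $\log r$ oscillates by $\lesssim d$ on the concentric disc of radius $2\rho$.

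Take a square grid of mesh at most $\rho$ and at least $\rho/2$. The squares meeting $\Gamma$ have a connected union, and their number is $\lesssim1$. So $\log r$ changes by $\lesssim d$ between $y_0$ and a real point of $\Gamma$. At that point $|u_n|^2=e_n\geq\nu$, so $|r-1|\lesssim d$. Hence $|r(y_0)-1|\lesssim d$.
\end{proof}

\begin{theorem}\label{Th-sep}
At a parameter point of size $\Lambda$, any two distinct eigenvalues with the same magnetization satisfy $d\gtrsim1$.
\end{theorem}

\begin{proof}
Suppose first that we are in case (b) and that the total spins differ. By \eqref{casimir}, the second derivative of $u_2-\tilde u_2$ with respect to $\zeta$ has modulus at least $1$ at $\zeta=1$. Bernstein's inequality then gives $d\geq N^{-2}$.

In all other cases Section \ref{S-orth} applies, and we may assume $d\leq d_0$. For $2\leq n\leq n_0$ put $\Psi=h_nh_n^*Y_n^{[-1]}$. This function is holomorphic on $0\leq\im y\leq1/2$. Indeed, the only possible poles there occur for $n=2$ and come from the factor $1/\vp^{[-1]}$ of $h_2^*$, which is cancelled by the factor $t_1^{[-1]}$ of $Y_2^{[-1]}$. Regrouping the factors gives
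\[
\Psi(x+i/2)=g_{n+1}(x)\,\overline{g_{n-1}(x)}\;\frac{\big(t_n(x+i/2)-\tilde t_n(x+i/2)\big)^2}{|\vp(x+in/2)|^2}.
\]
The last fraction has modulus $|u_n-\tilde u_n|^2\leq d^2$. Shifting the contour, we obtain
\[
\Big|\int|h_n(x)|^2\,Y_n(x-i/2)\,dx\Big|\leq d^2\|g_{n+1}\|\,\|g_{n-1}\| .
\]
Since $1=e_n-Y_n$, it follows that
\[
\|h_n\|^2\leq\int|h_n(x)|^2\,|e_n(x-i/2)|\,dx+d^2\|g_{n+1}\|\,\|g_{n-1}\| .
\]

The points with $|e_n(x-i/2)|<1/2$ contribute at most $\frac12\|h_n\|^2$ to the integral. At the other points $|e_n|\leq n^2$, and Lemma \ref{L-ratio} gives $|h_n|\lesssim d\,|g_n|$. Hence
\[
\|h_n\|^2\lesssim d^2\big(\|g_{n-1}\|^2+\|g_n\|^2+\|g_{n+1}\|^2\big).
\]

Let $G=\sum_n\|g_n\|^2$, which is finite and positive. Relation \eqref{orth} says that $G=\sum_n\int g_n\overline{h_n}$. By the Cauchy--Schwarz inequality and Lemma \ref{L-tail},
\[
G\leq\sum_n\|h_n\|^2\leq C\Lambda^Cd^2\,G+\tfrac12G .
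\]
Therefore $d\gtrsim1$.
\end{proof}

\begin{corollary}\label{C-family}
Given $\Lambda$, there are $\gamma\gtrsim1$ and $\lesssim1$ grid points $x_k\in\mathbb R$ and $y_k\in\mathbb C$, of modulus $\lesssim1$ and with $1/2-|\im y_k|\gtrsim1$, which have the following property. Let $A_1,\dots,A_K$ be the operator $\mathsf S^z/N$ together with the real and imaginary parts of
\[
\U_n(x_k)/2n,\qquad \C_n(y_k)/2n^2,\qquad 2\leq n\leq n_0+1 .
\]
These are commuting Hermitian operators of norm at most $1/2$. At every parameter point of size $\Lambda$, distinct pairs $(t,S)$ give joint eigenvalues at distance at least $\gamma$ in the maximum norm.
\end{corollary}

\begin{proof}
Different magnetizations are separated by $1/N$. For equal ones use Theorem \ref{Th-sep}. By periodicity in case (a), and by \eqref{far} in case (b), the suprema in $d$ may be restricted to $|\re y|\lesssim1$. By Lemma \ref{L-regular}, a grid of mesh $\gtrsim1$ then captures half of the lower bound.
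\end{proof}

\section{Continuation of the eigenstates}

\subsection{A perturbation lemma}

\begin{lemma}\label{L-step}
Let $(A_j)_{j\leq K}$ and $(A'_j)_{j\leq K}$ be two commuting families of Hermitian operators on $N$ qubits, of norm at most $1/2$. Suppose that $A$ has $2^N$ joint eigenvalues $a_\alpha$, at mutual distance at least $\gamma$ in the maximum norm, with unit eigenvectors $\psi_\alpha$. Suppose also that $\|A_j-A_j'\|\leq\kappa$ and $K\kappa^2\leq\gamma^2/100$.

$\mathsf{I)}$ The family $A'$ has $2^N$ distinct joint eigenvalues $a'_\alpha$, with unit eigenvectors $\psi_\alpha'$, such that
\[
\|a'_\alpha-a_\alpha\|_2\leq\sqrt K\kappa,\qquad |\langle\psi'_\alpha|\psi_\alpha\rangle|^2\geq1-2K\kappa^2/\gamma^2 .
\]

$\mathsf{II)}$ Let $J=\lceil5\gamma^{-2}(N+\log(1/\kappa))\rceil$. Let $\omega_1,\dots,\omega_K$ be independent, each a sum of $J$ independent uniform signs. Then the average
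\[
B=\mathbb E\big[e^{i\omega\cdot A'}e^{-i\omega\cdot A}\big]
\]
is within $2JK\kappa^2$, in operator norm, of a unitary which maps each $\psi_\alpha$ to a multiple of $\psi'_\alpha$.
\end{lemma}

\begin{proof}
We have $\sum_j\|(A'_j-a_{\alpha,j})\psi_\alpha\|^2\leq K\kappa^2$. So $A'$ has a joint eigenvalue $a'_\alpha$ within $\sqrt K\kappa\leq\gamma/10$ of $a_\alpha$. These $2^N$ points are distinct, so they exhaust the spectrum. The other ones are at distance at least $0.9\gamma$ from $a_\alpha$, and the same inequality then bounds the overlap. This proves $\mathsf{I)}$.

For $\mathsf{II)}$, expand
\[
B=\sum_{\alpha,\beta}\ \prod_j\cos^J(a'_{\beta,j}-a_{\alpha,j})\ |\psi'_\beta\rangle\langle\psi'_\beta|\psi_\alpha\rangle\langle\psi_\alpha| .
\]
For $\beta\neq\alpha$ one argument has modulus between $0.9\gamma$ and $1$. These terms have total norm at most $4^Ne^{-0.4J\gamma^2}\leq\kappa^2$. The terms with $\beta=\alpha$ map $\psi_\alpha$ to a multiple of $\psi'_\alpha$, whose modulus lies between $1-JK\kappa^2/2-2K\kappa^2/\gamma^2$ and $1$.
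\end{proof}

\subsection{Labelling of the eigenstates}

For $L\geq CN^2$, with $C$ a large absolute constant, we call
\begin{equation}\label{start}
\theta=\pi/2,\qquad \xi_a=aL,\qquad 0<\eta\leq1/(NL)
\end{equation}
a \emph{starting point}. In $\U_2(\xi_a)$ the normalized Lax operator of site $a$ is the permutation. At a starting point the other ones are $1+O(1/L)$. Hence
\begin{equation}\label{product}
\|\U_2(\xi_a)-i\sigma^z_a\|=O(N/L).
\end{equation}
Apply Lemma \ref{L-step} to $A_a=\sigma^z_a/4$ and $A'_a=\im\U_2(\xi_a)/4$. It shows that the spectrum is simple, and that for each $b\in\{\pm1\}^N$ one eigenvector is close to the basis state $|b\rangle$ with $\sigma_a^z=b_a$.

\begin{proposition}\label{P-label}
The spectrum is simple at all points of kind (a) and (b). The eigenvectors form $2^N$ families $\psi_b$, $b\in\{\pm1\}^N$, continuous up to phases, with $\psi_b$ close to $|b\rangle$ at the starting points.
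\end{proposition}

\begin{proof}
The points of kind (a) form a convex set. On a segment in this set the size is bounded. So Corollary \ref{C-family} and Lemmas \ref{L-regular} and \ref{L-step} propagate simplicity along it in steps of fixed length. The starting points form a connected set, so the labelling does not depend on which one is used.

At the isotropic point, Mukhin, Tarasov and Varchenko \cite{MTV} proved that every eigenspace of $\T$ is an irreducible $SU(2)$ multiplet. So the spectrum is simple there too. The labels extend to this point by continuity from $\theta=0$, $\xi=0$, $\eta>0$.
\end{proof}

We write $t_b$ for the eigenvalue on $\psi_b$. At the homogeneous periodic point we write $E_b$ for the energy given by \eqref{H}. The $E_b$ are all the eigenvalues of $H$, listed with multiplicity.

\subsection{The path and its complex neighbourhood}\label{S-path}

From now on $\Delta=\cosh\eta_*\geq1$ is a fixed rational number, and constants may depend on it. Choose a starting point, with $\eta=\eta_0$. Join it to the periodic chain by three segments:
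\begin{enumerate}
\item $\xi_a=a\ell$, with $\ell$ going from $L$ to $0$;
\item $\theta$ going from $\pi/2$ to $0$;
\item $\eta$ going from $\eta_0$ to $\eta_*$.
\end{enumerate}

If $\Delta>1$, take $\eta_0=\min(\eta_*,1/NL)$. Then the whole path has a size $\Lambda$ polynomial in $N$ and $L$.

If $\Delta=1$, use on the third segment the family of Corollary \ref{C-family} for the isotropic point, where $\Lambda=N$. Take $\eta_0\leq1/(NL)$ inverse polynomial and so small that Lemma \ref{L-step} applies between $\eta=0$ and every $\eta\leq\eta_0$. The first two segments again have polynomial size $\Lambda$.

In both cases, each segment carries a family of $K\lesssim1$ operators $A_j$, with Lipschitz constants $\lesssim1$ and with $2^N$ joint eigenvalues separated by $\gamma\gtrsim1$.

\begin{proposition}\label{P-holo}
There is $\rho\gtrsim1$ such that, around every point of the path, every $t_b$ continues holomorphically in $(\eta,\theta,\xi)$ to a polydisc of radius $\rho$. There $t_b(y)=\tr(\mathsf P\,\T(y))$, where $\mathsf P$ is a rank one projector which commutes with $\T$ and has norm at most $2$.
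\end{proposition}

\begin{proof}
Let $a$ be the joint eigenvalue of $\psi_b$ at the centre, and put $\mathsf K=\sum_j(A_j-a_j)^2$. At the centre $\mathsf K$ is Hermitian, with a simple eigenvalue $0$ and all the others at least $\gamma^2$.

By Lemma \ref{L-regular}, $\mathsf K$ is holomorphic and varies by at most $\gamma^2/4$ on a polydisc of radius $\gtrsim1$. It commutes with $\T$ there, by analytic continuation. Take for $\mathsf P$ its Riesz projector for the circle of radius $\gamma^2/2$ about $0$.
\end{proof}

\section{Algorithms for the spectrum and the dynamics}

\subsection{Preliminary comments}

Classical running time means the number of bit operations. A circuit \emph{implements} a unitary $W$ to accuracy $\ep$ if, for every unit vector $\psi$, it maps $\psi\otimes|0\rangle$ to within $\ep$ of $W\psi\otimes|0\rangle$. All circuits below use a fixed universal gate set, and their descriptions can be computed classically in time polynomial in their size bounds.

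The classical algorithm works with the Bethe equations in Wronskian form. Let $\eta>0$, $0<\theta\leq\pi/2$ and $M=N/2-S$. By a trigonometric polynomial of degree $m$ we mean a combination of $e^{i\eta(m-2k)y}$, $0\leq k\leq m$. We call it monic if the coefficient with $k=0$ is $1$.

For a dense set of complex parameters the Bethe vectors form a basis \cite{TV}. For these, every eigenvalue admits a nonzero $Q$ of degree $M$ with
\begin{equation}\label{TQ}
t\,Q=e^{i\theta}\vp^{[1]}Q^{[-2]}+e^{-i\theta}\vp^{[-1]}Q^{[2]} .
\end{equation}
The existence of a nonzero solution of a homogeneous linear system is a closed condition, so such a $Q$ exists for all parameters. By spin reversal there is also a nonzero $P$ of degree $N-M$ which solves \eqref{TQ} with $\theta$ replaced by $-\theta$.

Ordered by decreasing exponents, the equations \eqref{TQ} for the coefficients of $Q$ are triangular. By \eqref{limits}, their diagonal entries are the top coefficient of $\vp$ multiplied by
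\begin{equation}\label{pivot}
4\sin\big(\theta+i\eta(S+k)\big)\sin(i\eta k).
\end{equation}
For $k\geq1$ this has modulus at least $4\sin\theta\sinh\eta$. The same holds for $P$. So $Q$ and $P$ can be taken monic, and they are then computed from $t$ by recursion. Conversely, $t$ is recovered from $Q$ by division in \eqref{TQ}.

Eliminating $t$ shows that $(e^{i\theta}P^{[1]}Q^{[-1]}-e^{-i\theta}P^{[-1]}Q^{[1]})/\vp$ is invariant under $y\to y+i$. Being a rational function of $e^{2i\eta y}$, it is constant. Hence
\begin{equation}\label{Wr}
\frac{e^{i\theta}P^{[1]}Q^{[-1]}-e^{-i\theta}P^{[-1]}Q^{[1]}}{2i\sin(\theta+i\eta S)}=\prod_{a=1}^N\big(e^{i\eta y}-e^{2i\eta\xi_a}e^{-i\eta y}\big).
\end{equation}
This is a system $\mathcal G(\mathbf v)=\Phi(\xi)$ of $N$ quadratic equations for the vector $\mathbf v\in\mathbb C^N$ of the lower coefficients of $Q$ and $P$.

\subsection{Results}

\begin{theorem}\label{Th-classical}
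Fix a rational $\Delta\geq1$. There is a deterministic algorithm which, given $b\in\{\pm1\}^N$ and $p\in\mathbb N$, computes $E_b$ with error at most $2^{-p}$ in time polynomial in $N$ and $p$.
\end{theorem}

\begin{proof}
Take the path of Section \ref{S-path} with $L=CN^2$, so that $\Lambda$ is polynomial in $N$. Modify it by stopping $\ell$, $\theta$ and $\eta$ at $2^{-q}$ wherever they would go to $0$. Here $q=p+\operatorname{poly}(N)$. The new path stays within $N2^{-q}\leq\rho/2$ of the old one.

By Proposition \ref{P-holo} and Cauchy's estimates, the values of $t_b(i/2)$ and $t_b'(i/2)$ at the two endpoints differ by at most $2^{\operatorname{poly}(N)-q}$. At the exact endpoint $|t_b(i/2)|=|s(i)|^N\geq1$. So by \eqref{H} it suffices to compute $t_b$ at the end of the new path.

Call a quantity \emph{moderate} if it is bounded by $2^{\operatorname{poly}(N,q)}$, and \emph{small} if it is a suitable inverse of such a bound.

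\smallskip
\emph{Step 1: the starting point.} For $\theta=\pi/2$ the two limits in \eqref{limits} are opposite. Therefore
\[
\frac{t(y)}{\vp(y)}=\sum_{a=1}^Nz_a\,\frac{s'(y-\xi_a)}{s(y-\xi_a)}
\]
for some $z\in\mathbb C^N$. Divide \eqref{sov} by $4\vp(\xi_a+i/2)\vp(\xi_a-i/2)$. At the point \eqref{start} the equations become
\[
\mathcal F_a(z)\equiv z_a^2-1+R_a(z)=0,
\]
where $R_a$ is a quadratic polynomial whose coefficients have total modulus $O(N/L)$.

The map $z_a\mapsto z_a+b_a\mathcal F_a(z)/2$ sends the polydisc $|z_a+b_a|\leq1/2$ into itself, and it contracts distances by a factor $3/4$. The eigenvalue $t_b$ lies in this polydisc. Indeed, $u_2(\xi_a)=-iz_a+O(N\|z\|_\infty/L)$, while $u_2(\xi_a)=ib_a+O(N/L)$ by \eqref{product}. So the iteration converges to $t_b$, and gives any number of bits in polynomial time.

\smallskip
\emph{Step 2: local refinement.} On the new path, $\eta$, $\sin\theta$ and the differences $|e^{2i\eta\xi_a}-e^{2i\eta\xi_{a'}}|$, $a\neq a'$, all have moderate inverses. By Proposition \ref{P-holo} and \eqref{pivot}, the vector $\mathbf v$ attached to $t_b$ is holomorphic and moderate on a polydisc of small radius around each point of the path. It satisfies \eqref{Wr} there. Differentiating with respect to $\xi$ gives
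\[
D\mathcal G(\mathbf v)\;\frac{\partial\mathbf v}{\partial\xi}=\frac{\partial\Phi}{\partial\xi}.
\]
The matrix $\partial\mathbf v/\partial\xi$ is moderate, by Cauchy's estimates. The determinant of $\partial\Phi/\partial\xi$ is, up to sign, $(2i\eta)^N\prod_ae^{2i\eta\xi_a}$ times the Vandermonde determinant of the $e^{2i\eta\xi_a}$. So $\partial\Phi/\partial\xi$ has a moderate inverse, and therefore so has $D\mathcal G(\mathbf v)$.

The map $\mathcal G$ is quadratic, with moderate coefficients. By the Newton--Kantorovich theorem there is a small $\delta$ with the following property. If $t_b$ is known within $\delta$ at one point of the path, then Newton's method for \eqref{Wr} computes it at all points of the path within distance $\delta$. It does so to any number $p'$ of bits, in time $\operatorname{poly}(N,q,p')$.

\smallskip
\emph{Step 3: long steps.} Represent $t_b$ by its values at $y=0,i,\dots,Ni$. On the new path, passing between these values and the coefficients is a linear map which is moderate in both directions.

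Let $\sigma$ be the length along a segment, measured in the maximum norm. By Proposition \ref{P-holo}, the values are holomorphic in $\sigma$ on discs of radius $\rho'=\rho/2$, with a moderate bound $B_0$.

Suppose $t_b$ is known within $\delta$ at $\sigma$. Use Step 2 to compute the values at $D$ equally spaced nodes between $\sigma$ and $\sigma+\delta$. Evaluate their interpolating polynomials at the next point $\sigma'$, where $0\leq\sigma'-\sigma\leq\rho'/4$. By Hermite's remainder formula, the error with exact data is at most $2B_0\,2^{-D}$. Errors in the data are amplified by at most $D(D/\delta)^D$. So polynomial choices of $D$ and $p'$ give $t_b$ within $\delta$ at $\sigma'$.

Each step begins with a refinement, so errors do not accumulate. The number of steps is $\lesssim1$. A last refinement at the endpoint completes the algorithm.
\end{proof}

\begin{proposition}\label{P-circuit}
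Fix a rational $\Delta\geq1$. For every $\ep\in(0,1)$ there is a circuit of size polynomial in $N$ and $1/\ep$ which implements, to accuracy $\ep$, a unitary $W$ mapping each $|b\rangle$ to a multiple of the eigenvector $\psi_b$ of $H$.
\end{proposition}

\begin{proof}
We first implement the exponentials of the $A_j$. Consider the unitary matrices in Proposition \ref{P-unitary}, at the grid points of Corollary \ref{C-family}. They have polynomial dimension, and their entries can be computed to any precision in polynomial time.

For $\C_n$ this uses Jimbo's formula \cite{Ji}. Up to explicit diagonal gauge factors, the eigenvalues of $\check R(v)$ are products of the ratios $(s(ik+2iv)/s(ik-2iv))^{\pm1}$ with $1\leq k<n$. So $\check R^{\pm1}$ has at most exponential norm when $1/2-|v|\gtrsim1$.

Each of these unitary matrices can therefore be compiled into polynomially many gates. A normalized partial trace is the matrix element between maximally entangled states of the auxiliary register and a copy of it. Thus each $A_j$ is a block of a polynomial-size circuit. Hamiltonian simulation \cite{LC} then gives the controlled operators $e^{\pm iA_j}$, to any inverse polynomial accuracy.

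Next consider the operator $B$ of Lemma \ref{L-step}. Prepare $JK$ qubits in the uniform superposition, and let each one choose the sign of one exponential of $A_j$ and of one of $A'_j$. Then undo the preparation. The block of this circuit in which the $JK$ qubits start and end in $|0\rangle$ is $B$.

Apply this construction first to the pair of families in \eqref{product}. The error in Lemma \ref{L-step} is at most $\operatorname{poly}(N)L^{-2}\log L$. Choose $L$ polynomial in $N$ and $1/\ep$ so that it is below $\ep^2/16$. This fixes the path and $\Lambda$.

Then divide the path into steps over which the $A_j$ change by at most $\kappa$. There are $\lesssim1/\kappa$ steps, each with error $\lesssim\kappa^2\log(1/\kappa)$. For an inverse polynomial $\kappa$, their total error is below $\ep^2/16$.

Use fresh ancillas at each step. The block of the whole circuit is then the product of the operators $B$. It is within $\ep^2/8$ of a unitary $W$ of the required form, by Proposition \ref{P-label}. Since the circuit is unitary, it implements $W$ to accuracy $\ep/2$. Compile the gates with total error at most $\ep/2$.
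\end{proof}

\begin{theorem}\label{Th-ff}
Fix a rational $\Delta\geq1$. For every time $\tau$ and every $\ep\in(0,1)$, the evolution $e^{-i\tau H}$ of the periodic chain \eqref{H} is implemented to accuracy $\ep$ by a circuit of size polynomial in $N$, $1/\ep$ and $\log(2+|\tau|)$.
\end{theorem}

\begin{proof}
Let $W$ be given by Proposition \ref{P-circuit} for the accuracy $\ep/3$. Exactly, and whatever its phases are,
\[
e^{-i\tau H}=W\Big(\sum_be^{-i\tau E_b}|b\rangle\langle b|\Big)W^\dagger .
\]
For the middle factor, run the algorithm of Theorem \ref{Th-classical} reversibly on the register containing $b$, with $p=\log_2((2+|\tau|)/\ep)+O(1)$. Apply the phase, then undo the computation. This implements the middle factor to accuracy $\ep/3$. The errors made in $W$ and $W^\dagger$ do not depend on $\tau$.
\end{proof}

\section{Conclusion and outlook}

\subsection{Summary of the results}

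For the periodic $XXZ$ chain with $\Delta\geq1$, and for all its eigenstates, we have proved:
\begin{itemize}
\item An inverse polynomial separation of the joint spectrum of polynomially many bounded conserved operators.
\item The computation of each energy, from its label, to exponential precision in deterministic polynomial time.
\item Exponential fast-forwarding of the time evolution, on arbitrary initial states.
\end{itemize}
Applying $W^\dagger$ and then the classical algorithm also measures the energy to exponential precision with polynomial resources, as the general equivalence of \cite{AA} predicts.

\subsection{Comparison with earlier approaches}

The closest work is that of Lutz, Piroli, Styliaris and Cirac \cite{LPSC}. The operator $\mathsf K$ in Proposition \ref{P-holo} is their parent Hamiltonian. They prove a polynomial gap for the $XY$ chain and observe one numerically for Richardson--Gaudin models, where they assume that the eigenvalues can be computed efficiently. They leave general $XXZ$ eigenstates open, because the local charges contain exponentially many Pauli strings. The operators $\U_n$ and $\C_n$ avoid this obstacle, and Theorem \ref{Th-sep} supplies the gap. Products of two fused transfer matrices also underlie the quasilocal charges of \cite{IMP}.

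Continuation in variables attached to the eigenvalues, with a Taylor predictor, was introduced for Gaudin models in \cite{FESG}. What is added here is a proved lower bound on the step length. The averaging in Lemma \ref{L-step} is a coherent form of the phase randomization of \cite{BKS}.

\subsection{Outlook}

We have not optimized the exponents, and we make no claim of practical efficiency. The dependence on $1/\ep$ is polynomial rather than logarithmic. The label $b$ does not give the rank of $E_b$ in the ordered spectrum, so the results do not count the levels in a given energy window.

The main open case is $|\Delta|<1$. There the representation $V_n$ is unitary only for special $n$, and the contour shifts in Proposition \ref{P-orth} cross poles. A new orthogonality relation is needed. Given an analogue of Corollary \ref{C-family}, the continuation arguments should adapt.

\section{Appendix}

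We prove the form of the two-constants theorem used in Lemma \ref{L-regular}.

\begin{lemma}\label{L-two}
Let $\mathcal B\subset\mathbb R^k$ be a product of intervals of length at least $\rho$. Let $F$ be a matrix-valued function, holomorphic on the complex $\rho$-neighbourhood of $\mathcal B$ in the maximum norm. Suppose that $\|F\|\leq B$ on $\mathcal B$ and $\|F\|\leq Be^{A}$ on the neighbourhood, with $A\geq1$. Then $\|F\|\leq eB$ within distance $c\rho/(kA)^2$ of $\mathcal B$, where $c>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $k=1$, and let $z$ be within a small distance $\delta$ of $\mathcal B$. Choose a subinterval $I$ of length $\rho$ within distance $\delta$ of $z$. Let $G_I$ be the Green function of $\mathbb C\setminus I$ with pole at infinity.

The ellipse $G_I\leq1/2$ lies in the $\rho$-neighbourhood of $I$. The function $\log(\|F\|/B)-2AG_I$ is subharmonic between $I$ and the boundary of the ellipse, and it is nonpositive on both. Since $G_I(z)\leq C\sqrt{\delta/\rho}$, we get
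\[
\log(\|F(z)\|/B)\leq2CA\sqrt{\delta/\rho}.
\]

For general $k$, apply this to one variable after another. With $\delta=c\rho/(kA)^2$, each application increases the logarithm of the bound by at most $1/k$.
\end{proof}

\begin{small}
\begin{thebibliography}{99}
\bibitem{HNS} W. Hao, R. I. Nepomechie, A. J. Sommese, Phys. Rev. E 88 (2013) 052113.
\bibitem{MV} C. Marboe, D. Volin, J. Phys. A 50 (2017) 204002.
\bibitem{FESG} A. Faribault, O. El Araby, C. Str\"ater, V. Gritsev, Phys. Rev. B 83 (2011) 235124.
\bibitem{VD2} J. S. Van Dyke, E. Barnes, S. E. Economou, R. I. Nepomechie, \emph{Preparing exact eigenstates of the open XXZ chain on a quantum computer}, arXiv:2109.05607.
\bibitem{LPSC} M. Lutz, L. Piroli, G. Styliaris, J. I. Cirac, \emph{Adiabatic quantum state preparation in integrable models}, arXiv:2503.21741.
\bibitem{VCL} F. Verstraete, J. I. Cirac, J. I. Latorre, \emph{Quantum circuits for strongly correlated quantum systems}, arXiv:0804.1888.
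\bibitem{AA} Y. Atia, D. Aharonov, Nature Commun. 8 (2017) 1572.
\bibitem{GSS} S. Gu, R. D. Somma, B. \c{S}ahino\u{g}lu, Quantum 5 (2021) 577.
\bibitem{LPC} W. Lee, S. Pilatowsky-Cameo, S. Choi, \emph{Sustained growth of quantum circuit complexity in many-body Hamiltonian dynamics}, arXiv:2609.26885.
\bibitem{VD1} J. S. Van Dyke, G. S. Barron, N. J. Mayhall, E. Barnes, S. E. Economou, PRX Quantum 2 (2021) 040329.
\bibitem{LON} W. Li, M. Okyay, R. I. Nepomechie, arXiv:2201.03021.
\bibitem{So} A. Sopena, M. H. Gordon, D. Garc\'ia-Mart\'in, G. Sierra, E. L\'opez, Quantum 6 (2022) 796.
\bibitem{RN} D. Raveh, R. I. Nepomechie, Quantum 8 (2024) 1510.
\bibitem{Ru} R. Ruiz, A. Sopena, B. Pozsgay, E. L\'opez, arXiv:2411.15132.
\bibitem{Sk} E. K. Sklyanin, \emph{Quantum inverse scattering method. Selected topics}, arXiv:hep-th/9211111.
\bibitem{N} G. Niccoli, \emph{Antiperiodic spin-1/2 XXZ quantum chains by separation of variables: complete spectrum and form factors}, Nucl. Phys. B 870 (2013) 397.
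\bibitem{KR} A. N. Kirillov, N. Yu. Reshetikhin, J. Phys. A 20 (1987) 1565.
\bibitem{KNS} A. Kuniba, T. Nakanishi, J. Suzuki, J. Phys. A 44 (2011) 103001.
\bibitem{MN} J. M. Maillet, G. Niccoli, \emph{On quantum separation of variables}, arXiv:1807.11572.
\bibitem{Ji} M. Jimbo, Lett. Math. Phys. 10 (1985) 63.
\bibitem{CP} V. Chari, A. Pressley, Commun. Math. Phys. 142 (1991) 261.
\bibitem{MTV2} E. Mukhin, V. Tarasov, A. Varchenko, \emph{Reality property of discrete Wronski map with imaginary step}, Lett. Math. Phys. 100 (2012) 151.
\bibitem{DKM} S. E. Derkachov, G. P. Korchemsky, A. N. Manashov, Nucl. Phys. B 617 (2001) 375.
\bibitem{Fa} G. Faltings, Compositio Math. 48 (1983) 223.
\bibitem{MTV} E. Mukhin, V. Tarasov, A. Varchenko, \emph{Bethe algebra of homogeneous XXX Heisenberg model has simple spectrum}, arXiv:0706.0688.
\bibitem{TV} V. Tarasov, A. Varchenko, \emph{Bases of Bethe vectors and difference equations with regular singular points}, Int. Math. Res. Notices (1995) 637.
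\bibitem{LC} G. H. Low, I. L. Chuang, Quantum 3 (2019) 163.
\bibitem{IMP} E. Ilievski, M. Medenjak, T. Prosen, arXiv:1506.05049.
\bibitem{BKS} S. Boixo, E. Knill, R. D. Somma, Quantum Inf. Comput. 9 (2009) 833.
\end{thebibliography}
\end{small}

\end{document}
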